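\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dvsr}{div}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Galois orbits of torsion values]{Galois orbits of torsion values\\ of sections on elliptic surfaces}
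\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a non-isotrivial elliptic surface over a number field and a section whose value on some multiplicative fiber is not an algebraic unit, we determine, for all large $n$, the Galois orbits of the points where the section has order $n$. Their number is bounded, and each has size of order $n^2$. For almost every elliptic curve over $\Q(z)$ with a marked point, all but finitely many primitive parts of the associated elliptic divisibility sequence are irreducible.
\end{abstract}

\maketitle

\section{Introduction}
Fix a number field $K$, a smooth, projective, geometrically irreducible curve $\CC$ over $K$, and a relatively minimal, non-isotrivial elliptic surface $\pi:\EE\to\CC$ with zero section $O$. Sections are defined over $K$ unless we say otherwise. We write $\CC^0$ for the locus of good reduction, and we call $t\in\CC(\Kbar)$ a \emph{zero} of a section $R$ if $R(t)=O(t)$.

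A section $P$ of infinite order gives rise to the elliptic divisibility sequence
\[(nP)^*O=\sum_{m\mid n}D'_m,\]
where $D'_n$ is supported on the set $T_n$ of points at which $P$ has order exactly $n$. The degree of $D'_n$ grows like $n^2$. Ulmer and Urz\'ua \cite{UU21,UU22} showed that $D'_n$ is reduced for large $n$ and bounded the number of multiple points; see also \cite{CDMZ}. In this paper we find the factorization of $D'_n$ over $K$, under a hypothesis which almost always holds.

There is one geometric reason for such divisors to factor. For a section $R$ and $m\ge1$, let $\CC_m(R)$ be the part of $[m]^{-1}(R)$ lying over $\CC^0$. It is a finite \'etale cover of $\CC^0$ of degree $m^2$, and a zero $t\in\CC^0$ of $R$ has a canonical lift to it, namely $O(t)$. We call two such zeroes $t,t'$ \emph{Kummer equivalent} if, for every $m$, the points $O(t)$ and $O(t')$ lie on the same $K$-irreducible component of $\CC_m(R)$. Conjugate zeroes are Kummer equivalent, and our results say that the converse holds.

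If $\EE$ has multiplicative reduction at $t_0\in\CC(\Kbar)$, some positive multiple of $R$ meets the identity component $\G_m$ of that fiber. We say that $R$ is a \emph{non-unit section} if, for some such $t_0$, the resulting element of $\Kbar^\times$ is not an algebraic unit.

\begin{thm}\label{thm:main}
Let $P$ be a non-unit section. There are a constant $c>0$ and an integer $e\ge1$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item Two points of $T_n$ are conjugate over $K$ if and only if they are Kummer equivalent as zeroes of $nP$.
\item Every $t\in T_n$ satisfies $[K(t):K]\ge cn^2$. In particular, the number of irreducible components of $D'_n$ is bounded.
\item If $n$ is prime to $e$, then $D'_n$ is irreducible over $K$ if and only if $\CC_e(P)$ is.
\item If the $j$-invariant has only simple poles and $P$ is not divisible by any prime in the group of sections over $\Kbar$, then $D'_n$ is irreducible over $K$.
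\end{enumerate}
\end{thm}

This will be deduced from a result which is uniform over a group of sections of any rank.

\begin{thm}\label{thm:group}
Let $\Lambda$ be a group of sections in which every element of infinite order is a non-unit section. There is a finite set $\Sigma\subset\CC(\Kbar)$ such that, for every $R\in\Lambda$ of infinite order, two zeroes of $R$ outside $\Sigma$ are conjugate over $K$ if and only if they are Kummer equivalent.
\end{thm}

The hypotheses of Theorem~\ref{thm:main}(4) are generic. Consider the family of \cite{UU22},
\begin{equation}\label{eq:family}
y^2+a_3y=x^3+a_2x^2+a_4x,\qquad P=(0,0).
\end{equation}

\begin{thm}\label{thm:density}
Fix $d\ge1$, and order the triples $(a_2,a_3,a_4)\in\Z[z]^3$ with $\deg a_i\le id$ by their largest coefficient in absolute value. For a set of triples of density one, $D'_n$ is irreducible over $\Q$ for all but finitely many $n$.
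\end{thm}

We expect Theorem~\ref{thm:main} to hold for every section of infinite order, but our method needs the non-unit hypothesis. On the Legendre curve, for instance, it treats the point with abscissa $3$ and does not treat the point with abscissa $2$.

\subsection{A model case}
The following outline is not used later. Suppose that $n$ is prime and that, $p$-adically near a singular fiber, $\EE$ is the Tate curve $\G_m/s^\Z$ and $P$ is the constant $p$. The nearby zeroes of $nP$ are the solutions of $s^k=p^n$ for varying $k$. For $k$ prime to $n$, they form a ``circle'' of $k$ conjugate points. A factorization of $D'_n$ therefore colors the integers $k$ in an interval of length about $n$.

The Hodge index theorem on $\CC$ forces the colors to alternate very regularly. This is no contradiction, since they might alternate periodically. But the zeroes lift to $\CC_m(nP)$, where the circles are sorted onto separate branches according to $k$ modulo $m$. If that cover is irreducible, the Hodge index theorem on it forces the same regularity along progressions of difference $m$. By a theorem of Roth \cite{Roth}, no non-trivial coloring is so regular for all $m$.

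\subsection{Sketch of the general case}
Given two Kummer equivalent Galois orbits, we lift the difference of their probability measures to a divisor on $\CC_m(R)$, and we estimate the Dirichlet energy of its $p$-adic potential in two ways. The upper bound is logarithmic in the height of $R$ and in $m$. It rests on the transversality of $R$ and $O$. The lower bound is a discrepancy along arithmetic progressions. In general a circle splits into several local Galois orbits, but the covers detect this splitting too.

The irreducibility problem was studied by Ingram, Mah\'e, Silverman, Stange, and Streng \cite{IMSSS}. For constant surfaces without complex multiplication, and with a condition on $P^*O$, they proved that $D'_\ell$ is irreducible for a set of primes $\ell$ of positive lower density. They left the non-constant case open. For non-isotrivial surfaces, the best general degree bound that we know is $[K(t):K]\gg n/\log n$, which follows from \cite{Masser} and \cite{Sil83}; bounds of this kind drive the work of Masser and Zannier \cite{MZ}. DeMarco and Mavraki \cite{DM} proved that the Galois orbits of torsion values equidistribute.

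Our hypothesis plays the role of the non-integral $j$-invariant in Serre's first open image theorem \cite{Serre}. Bounding energies by means of small discs and the product formula is the method of Favre and Rivera-Letelier \cite{FRL} on $\P^1$. The new step is to apply it on all the covers $\CC_m(R)$ and combine the results by Roth's argument.

\subsection{Plan of the paper}
Section~\ref{s:degrees} gives a first lower bound for the degree of a zero. Section~\ref{s:energy} defines the energy, and Section~\ref{s:upper} bounds it from above. Section~\ref{s:tate} describes the zeroes near a multiplicative fiber and relates the energy to a discrepancy, which is estimated in Section~\ref{s:roth}. Theorems~\ref{thm:main} and \ref{thm:group} are proved in Section~\ref{s:proofs}. Section~\ref{s:examples} contains examples and the proof of Theorem~\ref{thm:density}.

\section{Degrees of zeroes}\label{s:degrees}
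Until Section~\ref{ss:mono}, we fix $\Lambda$ as in Theorem~\ref{thm:group}. It is finitely generated, say of rank $r\ge1$. We fix generators $P_i$ consisting of the non-zero torsion elements and a basis of a complement to the torsion subgroup. Let $|R|$ be the square root of the canonical height of $R$. The positive constants $c$ and $C$, and those implied by $\ll$, depend only on $K$, $\EE$, $\Lambda$, and choices made once and for all. They may change from line to line.

\subsection{An open set}\label{ss:U}
Choose a non-empty affine open $U\subset\CC^0$, defined over $K$, small enough that:
\begin{enumerate}
\item $\EE$ has an equation $y^2=x^3+Ax+B$ over $U$, with $A,B\in\OO(U)$, and both its discriminant and $j$ are units on $U$;
\item the coordinates of the $P_i$ lie in $\OO(U)$;
\item $U$ is a principal open subset of a plane curve $\Psi(z,z')=0$, and $\partial\Psi/\partial z'$ is a unit on $U$.
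\end{enumerate}
Thus $z$ is an \'etale coordinate on $U$.

\subsection{Results from the literature}\label{ss:quoted}
For $t\in\CC^0(\Kbar)$, let $\Lambda_t$ be the group of those $R\in\Lambda$ which vanish at $t$. It is torsion free. We use the following four theorems.
\begin{enumerate}
\item The points $t$ with $\Lambda_t\ne0$ have bounded height \cite{Sil83}.
\item Only finitely many $t$ have $\Lambda_t$ of rank at least two \cite{BC}. (The reference treats base changes of the Legendre family, to which we reduce by a finite cover of $\CC$.)
\item The number of multiple zeroes of a section of infinite order is bounded by a constant depending only on $\EE$ \cite[Thm.~1.1]{UU21}.
\item An elliptic curve with a Weierstrass equation of bounded height over a number field of degree $D$ has at most $CD^2$ points over that field with canonical height less than $1/(CD)$. Here $C$ depends only on the height bound. This is a weak form of the theorem of \cite{Masser}.
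\end{enumerate}

\begin{prop}\label{prop:degree}
Let $\gamma=1/(r+3)$. There is a finite set $\Sigma$, containing the complement of $U$, with the following property. If $t\notin\Sigma$ and $\Lambda_t\ne0$, then $\Lambda_t$ is cyclic, $t$ is a simple zero of its generator $R$, and
\[[K(t):K]\ge|R|^\gamma.\]
\end{prop}

\begin{proof}
By (2) we may assume that $\Lambda_t=\Z R$. Put $D=[K(t):\Q]$, and consider the sections $Q\in\Lambda$ with $|Q|\le L$, where $L\ge1$. There are at least $cL^r$ of them. By (1), the points $Q(t)$ lie in a ball of radius $CL$ in a Euclidean space of dimension at most $r-1$, for the norm given by the canonical height on the fiber.

Cover this ball by $O((L\sqrt D)^{r-1})$ sets of diameter less than $(CD)^{-1/2}$. By (4), each contains at most $CD^2$ of the points $Q(t)$. So two of the sections agree at $t$ once $L$ exceeds $CD^{(r+3)/2}$, and therefore $|R|\ll D^{(r+3)/2}$.

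This gives the inequality when $|R|$ is large. The conjugates of a multiple zero are multiple zeroes, so by (3) the zero $t$ is simple when $|R|$ is large. Finally, we add to $\Sigma$ the zeroes of the finitely many non-zero sections of smaller norm.
\end{proof}

\section{The energy of a divisor}\label{s:energy}
Let $L$ be a number field. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and put $\epsilon_v=[L_v:\Q_v]/[L:\Q]$. Let $Y$ be a smooth projective curve over $L$ whose components are geometrically irreducible. Let $Z=\sum a_iy_i$ be a divisor with $a_i\in\Q$ and distinct $y_i\in Y(L)$, of degree zero on each component. Choose a uniformizer $z_i$ at each $y_i$.

\subsection{Potentials}
Write $\lambda_v$ for the N\'eron function of $Z$ at $v$, which is well defined up to a constant on each component. At an archimedean place, it is harmonic away from the $y_i$, and $\lambda_v+a_i\log|z_i|_v$ is harmonic near $y_i$.

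At a finite place, let $\Gamma$ be a skeleton of the Berkovich curve $Y^{an}$ punctured at the $y_i$. It is a finite metric graph with an infinite ray leading to each puncture, and we are free to enlarge it and to add punctures with $a_i=0$. Then $\lambda_v$ factors through the retraction to $\Gamma$ and is affine on edges. Its outgoing slopes at each vertex add up to zero, and its slope toward $y_i$ is $a_i$. See \cite{Gross,Zhang,BPR} for these facts. Put
\[I_v(Z)=\sum_ia_i\lim_{y\to y_i}\bigl(\lambda_v(y)+a_i\log|z_i(y)|_v\bigr).\]

\begin{lemma}\label{lemma:hodge}
We have $\sum_v\epsilon_vI_v(Z)\le0$.
\end{lemma}

\begin{proof}
We may assume that the $a_i$ are integers. Choose a rational function $\phi$ of order $a_i$ at each $y_i$, and put $Z'=Z-\dvsr\phi$. Then $I_v(Z)$ is the local N\'eron pairing of $Z'$ and $Z$, minus $\sum a_i\log|(\phi z_i^{-a_i})(y_i)|_v$. The second term disappears on summing over $v$, by the product formula. The sum of the local pairings is the negative of the N\'eron--Tate pairing of $Z$ with itself \cite{Faltings,Hriljac,Gross}.
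\end{proof}

By \emph{isolating discs} at $v$ we mean pairwise disjoint open neighborhoods $B_i$ of the $y_i$ such that $z_i$ maps $B_i$ isomorphically onto a disc $\{|z|_v<r_i\}$. Given these, we define the \emph{energy} of $Z$ at a finite place to be
\[\DD_v(Z)=\int_{\Gamma\setminus\bigcup B_i}(\lambda_v')^2.\]
At an archimedean place we put $\DD_v(Z)=0$.

\begin{lemma}\label{lemma:discs}
For any isolating discs, $I_v(Z)\ge\sum_ia_i^2\log r_i+\DD_v(Z)$.
\end{lemma}

\begin{proof}
Remove the discs $|z_i|_v<\varepsilon$. Consider the Dirichlet integral of $\lambda_v$ over what remains of $\Gamma$, or, in the archimedean case, $1/2\pi$ times its Dirichlet integral over what remains of $Y(\C)$. Integration by parts shows that it equals
\[I_v(Z)-\sum a_i^2\log\varepsilon+o(1).\]
The annulus $\varepsilon<|z_i|_v<r_i$ contributes at least $a_i^2\log(r_i/\varepsilon)$. At a finite place this is because the slope there is $a_i$. At an archimedean place it follows from the Cauchy--Schwarz inequality, since the mean of $\lambda_v$ on a circle is $-a_i\log|z_i|$ plus a constant. Now let $\varepsilon\to0$.
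\end{proof}

\section{An upper bound for the energy}\label{s:upper}
Let $R\in\Lambda$ have norm $n=|R|\ge2$, and let $\ZZ$ be the set of simple zeroes of $R$ in $U$. A function $f:\ZZ\to\Q$ is \emph{$m$-balanced} if it is invariant under $\Gal(\Kbar/K)$ and the divisor
\[Z_m(f)=\sum_{t\in\ZZ}f(t)\,O(t)\]
has degree zero on each geometric component of $\CC_m(R)$. We regard $Z_m(f)$ as a divisor on the smooth completion of $\CC_m(R)$, with uniformizer $z-z(t)$ at $O(t)$. Put $\|f\|^2=\sum f(t)^2$.

\begin{prop}\label{prop:upper}
Suppose that $f$ is $m$-balanced. At any finite place $v$, there are isolating discs lying over $U$ for which
\[\DD_v(Z_m(f))\ll\|f\|^2\log(mn).\]
\end{prop}

The proof occupies the rest of the section. We work over a Galois extension $L/K$ over which the points of $\ZZ$ and the geometric components of $\CC_m(R)$ are defined.

\subsection{Local sizes}
Let $\varphi_1,\varphi_2,\dots$ be finitely many generators of $\OO(U)$, including $z$, $z'$, $A$, and $B$. The estimates below involve finitely many polynomials and polynomial identities over $K$, independent of $R$ and $m$. Put $c_v=p$ if $v$ lies over one of the finitely many primes $p$ at which their coefficients are not integral. Put $c_v=2$ if $v$ is archimedean, and $c_v=1$ otherwise. For $t\in\ZZ$, define
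\[H=H_v(t)=c_v\max\bigl(1,\max_i|\varphi_i(t)|_v\bigr).\]
Any fixed element of $\OO(U)$ that we use then has absolute value at most $H^C$ at $t$, and any fixed unit has absolute value at least $H^{-C}$. By \ref{ss:quoted}(1),
\begin{equation}\label{eq:H}
\sum_v\epsilon_v\log H_v(t)\ll1.
\end{equation}

By \ref{ss:U}(3) and Newton's method, there is an analytic family of points $t_\zeta\in U$, for $|\zeta|_v<H^{-C}$, with
\[t_0=t,\qquad z(t_\zeta)=z(t)+\zeta,\qquad|\varphi_i(t_\zeta)-\varphi_i(t)|_v\le H^C|\zeta|_v.\]

\subsection{The motion of $R$}
Say that a section $Q$ \emph{moves by at most $\delta$} if $Q(t)$ and $Q(t_\zeta)$ have coordinate vectors $a$ and $a'$ in $\P^2$ with $\|a\|_v=1$ and $\|a-a'\|_v\le\delta$. The $P_i$ move by at most $H^C|\zeta|_v$.

Addition is given by finitely many triples of bihomogeneous forms over $\OO(U)$ with no common zero, each of which computes the sum wherever it does not vanish \cite{BL}. By the Nullstellensatz, one triple has norm at least $H^{-C}$ at any given pair of normalized points in the fiber over $t$. Hence if $Q_1$ and $Q_2$ move by at most $\delta$, where $|\zeta|_v\le\delta<H^{-C}$, then $Q_1\pm Q_2$ moves by at most $H^C\delta$.

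By repeated doubling, $R$ is obtained from the $P_i$ in $O(\log n)$ additions and subtractions. So, with $C$ large enough, if we put
\[\rho=H^{-C\log n}\min(1,|m|_v)^2,\]
then $R$ moves by less than $H^{-4}\min(1,|m|_v)^2$ whenever $|\zeta|_v<\rho$. Since $R(t)=(0:1:0)$, the rational function $\psi=-x(R)/y(R)$ is analytic and bounded by $1$ on this disc.

\subsection{Lifting the disc}
We claim that the disc $|\zeta|_v<\rho$ lifts to $\CC_m(R)$, with center $O(t)$. At an archimedean place this holds because the disc is simply connected.

At a finite place, choose a scalar $\beta$ with $|\beta|_v=H$. The equation with coefficients $A\beta^{-4}$ and $B\beta^{-6}$ is integral on the disc, and $R$ is the point of its formal group with parameter $\beta\psi$. The series $m^{-2}[m](mX)=X+\cdots$ has integral coefficients, so it has an inverse with integral coefficients. Since $|\beta\psi|_v<|m|_v^2$, we may divide $R$ by $m$ in the formal group. This proves the claim.

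\subsection{Separating the discs}
Because $t$ is a simple zero, $\psi'(t)=(d\psi/dz)(t)$ is a non-zero element of $L$. The function $\psi/\zeta$ is bounded by $1/\rho$ on the disc. Thus $|\psi'(t)|_v\le1/\rho$, and by the Schwarz lemma $R$ has no zero other than $t$ with $|\zeta|_v<|\psi'(t)|_v\rho^2$.

Let $r_{t,v}$ be $|\psi'(t)|_v\rho^2$ at finite places, and one third of this at archimedean places. The discs with these radii are disjoint. Indeed, if two of them met, the corresponding branches of $z^{-1}$ would agree on the smaller one. The center of the smaller would then lie in the zero-free region around the center of the larger.

Their lifts are therefore isolating discs. By \eqref{eq:H} and the product formula for $\psi'(t)$,
\[\sum_v\epsilon_v\log(1/r_{t,v})\ll\log(mn).\]
Lemmas~\ref{lemma:hodge} and \ref{lemma:discs} now give
\[\sum_v\epsilon_v\DD_v(Z_m(f))\ll\|f\|^2\log(mn).\]
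The divisor and the radii are equivariant under $\Gal(L/K)$, so the energy is the same at all places over a given place of $K$. These places have total weight at least $1/[K:\Q]$. This completes the proof of Proposition~\ref{prop:upper}.\qed

\section{Zeroes near a multiplicative fiber}\label{s:tate}

\subsection{Tate coordinates}
From now on $t_0$ denotes a point of multiplicative reduction, of type $I_b$. Fix an embedding of $\Kbar$ into $\overline{\Q}_p$. Let $F$ be a sufficiently large finite extension of $\Q_p$ containing $K(t_0)$, and normalize $\ord$ so that $\ord F^\times=\Z$.

The Tate parameter has a zero of order $b$ at $t_0$, so it equals $s^b$ for an analytic coordinate $s$ defined over $F$. Over a small punctured disc $\ord s>\tau_0$, the surface is the Tate curve $\G_m/s^{b\Z}$ \cite[Ch.~V]{Sil94}. Tate's parameterization is a local analytic isomorphism onto the smooth part of $\EE$, so sections lift to functions that are meromorphic at $s=0$. After shrinking the disc, each $R\in\Lambda$ is thus represented by
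\[\theta_R\,s^{-\kappa_R}h_R(s),\]
where $\theta_R\in F^\times$, $\kappa_R\in\Z$, and $h_R\in1+sF[[s]]$ satisfies
\[\ord(h_R(s)-1)\ge\ord s-\tau_0.\]
The series with this bound form a group, so one disc works for all of $\Lambda$.

The map $R\mapsto\ord\theta_R$ is a homomorphism, and $\theta_R^b$ is the value of $bR$ at $t_0$. As $t_0$ and the embedding vary, our hypothesis says that these homomorphisms have no common non-zero root in $\Lambda\otimes\Q$. Finitely many of them already have this property, and those have no common non-zero root in $\Lambda\otimes\R$ either. We fix such a finite collection of choices.

Now let $R\in\Lambda$ have large norm $n$. Replacing $R$ by $-R$ if necessary, one of these choices gives
\[n\ll N\ll n,\qquad\text{where }N=\ord\theta_R.\]
We work with that choice and drop the subscript $R$.

\subsection{Circles}
Let $\Delta$ be the disc $\ord s>(\log n)^2$, let $\Delta'=\Delta\setminus\{t_0\}$, and put
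\[X=N/(\log n)^2.\]
Since $n$ is large, we have $\Delta'\subset U$ and $X\le n$. For $1\le k\le n$ we have $\ord k\ll\log n$, so $h^{1/k}=\exp(k^{-1}\log h)$ converges on $\Delta$ and is congruent to $1$. Hence
\[s_k=s\,h^{-1/k}\]
is another coordinate on $\Delta$. It is defined over $F$, and $\ord s_k=\ord s$.

A point of $\Delta'$ is a zero of $R$ if and only if $s^k=\theta h(s)$ for some $k\equiv\kappa\pmod b$. In that case $\ord s=N/k$, so $1\le k<X$. The zeroes in $\Delta'$ therefore fall into \emph{circles}
\[S_k=\{t\in\Delta\mid s_k(t)^k=\theta\},\qquad1\le k<X,\quad k\equiv\kappa\pmod b.\]
The circle $S_k$ consists of $k$ simple zeroes. For other $k$ we put $S_k=\emptyset$.

Let $w$ be the number of roots of unity in $F$. The next lemma uses the argument of Schinzel's theorem on abelian binomials \cite{Schinzel}.

\begin{lemma}\label{lemma:local}
Let $d=\gcd(k,wN)$. Two points of $S_k$ at which $s_k^{k/d}$ takes the same value are conjugate over $F$, and hence over $K$.
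\end{lemma}

\begin{proof}
Let $F_\infty$ be obtained by adjoining all roots of unity to $F$. By Kummer theory, $\Gal(\overline F/F_\infty)$ acts on the $k$-th roots of $\theta$ through the full group of roots of unity of order dividing $k/d_0$, where $d_0\mid k$ and $\theta=\beta^{d_0}$ for some $\beta\in F_\infty$. It suffices to show that $d_0\mid wN$.

Let $\sigma\in\Gal(F_\infty/F)$ raise the $d_0$-th roots of unity to the power $a$. Because this Galois group is abelian, it fixes $\sigma(\beta)/\beta^a$. So this element lies in $F$, and taking valuations gives $d_0\mid(a-1)N$. The greatest common divisor of $d_0$ and all these $a-1$ is the number of $d_0$-th roots of unity in $F$, which divides $w$.
\end{proof}

\subsection{Discrepancies}
For a real function $\mathsf A$ on the integers $1\le i<J$ and a modulus $\nu$, put
\[V(\mathsf A,\nu)=\sum_{a\bmod\nu}\int_0^J\Bigl(\sum_{\substack{i<\xi\\ i\equiv a\ (\nu)}}\mathsf A(i)\Bigr)^2d\xi.\]
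Given a function $f$ on $\ZZ$, an integer $d\ge1$, and a $d$-th root $\alpha$ of $\theta$, we take $J=X/d$ and define
\[\mathsf A_\alpha(i)=\sum_{\substack{t\in S_{di}\\ s_{di}(t)^i=\alpha}}f(t).\]

\begin{prop}\label{prop:disc}
Suppose that $m=d\mu\le n$ and that $f$ is $m$-balanced. Then
\[\sum_{\alpha^d=\theta}V(\mathsf A_\alpha,b\mu)\ll\mu J\,\|f\|^2\log n.\]
\end{prop}

\begin{proof}
Over $\Delta'$, the cover $\CC_m(R)$ is the disjoint union of the curves
\[W^m=\theta h\,s^{-k},\]
where $k\equiv\kappa\pmod b$ runs over a set of representatives modulo $bm$. Changing $k$ by $bm$ corresponds to changing $W$ by the period $s^b$. If $t\in S_k$, then $O(t)$ is the point $W=1$ on the curve with index $k$.

Suppose that $k=di$, and put $W_1=Wh^{-1/m}$. The curve then splits into the pieces
\[Y_{i,\alpha}:\quad W_1^\mu=\alpha s^{-i}\qquad(\alpha^d=\theta).\]
The piece $Y_{i,\alpha}$ depends only on $\alpha$ and on $i$ modulo $b\mu$, and different such data give disjoint pieces. At $W=1$ we have $W_1^\mu s^i=s_{di}^i$. So the mass of $Z_m(f)$ on the part of $Y_{i,\alpha}$ over $\ord s>\tau$ is
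\[M_{i,\alpha}(\tau)=\sum_{\substack{i'<N/(d\tau)\\ i'\equiv i\ (b\mu)}}\mathsf A_\alpha(i').\]

Let $g=\gcd(i,\mu)$. Then $Y_{i,\alpha}$ is a union of $g$ punctured discs, on each of which $s$ is a constant times the $(\mu/g)$-th power of a coordinate. Consider the ray leading to the puncture in one of them. Its length element is a fixed multiple of $(g/\mu)\,d\tau$. The slope of the potential at a point of the ray is the mass of $Z_m(f)$ in the subdisc cut off by that point.

These rays avoid the isolating discs of Proposition~\ref{prop:upper}. Indeed, the unit $j$ has constant absolute value on any open disc over $U$, whereas $|j|$ is strictly monotone along the rays. By the Cauchy--Schwarz inequality, the $g$ rays of $Y_{i,\alpha}$ therefore contribute
\[\gg\frac1\mu\int_{(\log n)^2}^\infty M_{i,\alpha}(\tau)^2\,d\tau\]
to the energy. The substitution $\xi=N/(d\tau)$ takes the range of integration to $0<\xi<J$, and there $|d\tau/d\xi|\ge N/(dJ^2)\ge1/J$. Summing over $i$ and $\alpha$ gives
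\[\DD_v(Z_m(f))\gg\frac1{\mu J}\sum_\alpha V(\mathsf A_\alpha,b\mu),\]
and Proposition~\ref{prop:upper} finishes the proof.
\end{proof}

\section{Discrepancy in arithmetic progressions}\label{s:roth}
We need a form of Roth's theorem \cite{Roth} for real-valued functions and moduli divisible by $b$. The proof is his.

\begin{lemma}\label{lemma:roth}
Let $J\ge8b$ and $M=\lfloor(J/4b)^{1/2}\rfloor$. For every real function $\mathsf A$ on the integers $1\le i<J$,
\[\sum_{\mu=1}^M\frac{V(\mathsf A,b\mu)}{\mu}\ge10^{-4}M^2\sum_{i\le J/4}\mathsf A(i)^2.\]
\end{lemma}

\begin{proof}
Write $\nu=b\mu$, and let $\sigma_\nu(y)$ be the sum of the $\mathsf A(i)$ with $i\le y$ and $i\equiv y\pmod\nu$. This is the inner sum in $V(\mathsf A,\nu)$ when $a\equiv y$ and $y<\xi\le y+\nu$. Since $\nu\le J/4$, the left side of the lemma is at least
\[E=\sum_{\mu\le M}\ \sum_{y\le J/2}\sigma_{b\mu}(y)^2.\]

Let $H=\lfloor M/6\rfloor+1$. For an integer $I\in[J/4,J/2]$, let $\mathsf A^I$ agree with $\mathsf A$ on $[1,I]$ and vanish elsewhere. Put
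\[W_\nu(y)=\sum_{l=0}^{H-1}\mathsf A^I(y-l\nu).\]
For each real $x$, Dirichlet's theorem gives $\mu\le M$ with $b\mu x$ within $1/M$ of an integer, and then $|\sum_{l<H}e^{2\pi ilb\mu x}|\ge H/2$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_{\mu\le M}\sum_yW_{b\mu}(y)^2\ge\frac{H^2}4\sum_{i\le J/4}\mathsf A(i)^2.
\end{equation}

On the other hand, $W_\nu(y)$ is the difference of the partial sums of $\mathsf A^I$ along a progression up to $y$ and up to $y-H\nu$. It vanishes for $y>I+H\nu$. Hence
\[\sum_yW_\nu(y)^2\le4\sum_{y\le I}\sigma_\nu(y)^2+2H\sum_{I-\nu<y\le I}\sigma_\nu(y)^2.\]
We average over the possible $I$, of which there are at least $J/8$. Each $y$ occurs in the last sum for at most $\nu$ of them, and $H\nu\le bM^2\le J/4$. So the average of the left side of \eqref{eq:parseval} is at most $8E$. As $H\ge M/6$, the lemma follows.
\end{proof}

Suppose now that $f$ is $m$-balanced for every $m$, and that $J=X/d\ge8b$. Divide the inequality of Proposition~\ref{prop:disc} by $\mu$, sum over $\mu\le M$, and apply the lemma. We obtain
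\begin{equation}\label{eq:key}
\sum_{\alpha^d=\theta}\ \sum_{i\le J/4}\mathsf A_\alpha(i)^2\ll J^{1/2}\,\|f\|^2\log n.
\end{equation}

\section{Proof of main theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:group}}
Let $t$ and $t'$ be Kummer equivalent zeroes of $R$ outside the set $\Sigma$ of Proposition~\ref{prop:degree}. Write $\Lambda_t=\Z R_0$ and $R=aR_0$ with $a\ge1$. The section $R_0$ is a component of $\CC_a(R)$ which contains $O(t)$, so it also contains $O(t')$. By symmetry, $\Lambda_t=\Lambda_{t'}$. Moreover $\CC_m(R_0)$ is open and closed in $\CC_{am}(R)$, so $t$ and $t'$ are Kummer equivalent as zeroes of $R_0$.

We may thus assume that $R=R_0$. After adding to $\Sigma$ the zeroes of finitely many sections, we may also assume that $n=|R|$ is as large as we please. Suppose that the Galois orbits $G$ and $G'$ of $t$ and $t'$ are distinct, with $|G|\le|G'|$. Both lie in $\ZZ$, and $|G|\ge n^\gamma$.

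We first show that $G$ is well spread over the circles. Counting the zeroes in $\Delta'$, and bounding $R\cdot O$ by the height, we have
\[X^2\ll|\ZZ|\ll n^2.\]
For $0\le\xi\le X$, let $\Phi_G(\xi)$ and $\Phi(\xi)$ be the proportions of $G$ and of $\ZZ$ which lie on circles $S_k$ with $k<\xi$. The function $1_G/|G|-1_\ZZ/|\ZZ|$ is $1$-balanced, and its squared norm is at most $n^{-\gamma}$. Proposition~\ref{prop:disc} with $m=1$ gives
\begin{equation}\label{eq:spread}
\frac1X\int_0^X(\Phi_G-\Phi)^2\,d\xi\ll n^{-\gamma}\log n.
\end{equation}

Put $\eta=n^{-\gamma/4}$. Both functions are non-decreasing and vanish at $0$, and $\Phi$ increases by $O((l+1)/X)$ on an interval of length $l$. If they differed by more than $\eta$ at a point of $[0,X/2]$, they would differ by more than $\eta/2$ on an adjacent interval of length $c\eta X$. This contradicts \eqref{eq:spread}. So $|\Phi_G-\Phi|\le\eta$ on $[0,X/2]$.

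Call $S_k$ a \emph{middle circle} if $X/8<k\le X/4$. We have shown that each middle circle contains a proportion at most $3\eta$ of $G$. We have also shown that the middle circles together contain a proportion at least
\begin{equation}\label{eq:middle}
cX^2/n^2-2\eta\gg(\log n)^{-4}.
\end{equation}

Now take
\[f=\frac{1_G}{|G|}-\frac{1_{G'}}{|G'|},\qquad\text{so that}\quad\|f\|^2\le\frac2{|G|}.\]
The lifts of $G$ and $G'$ to $\CC_m(R)$ lie on one $K$-irreducible component. Galois permutes its geometric components transitively, so each of them receives the same share of both orbits. Thus $f$ is $m$-balanced for every $m$.

For a divisor $d$ of $wN$, let $p_d$ be the proportion of $G$ lying on middle circles with $\gcd(k,wN)=d$, and put $J=X/d$. There are at most $J/4$ such circles, so
\begin{equation}\label{eq:pd1}
p_d\le\eta J.
\end{equation}
Suppose that a point of $G$ lies on such a circle $S_{di}$, and let $\alpha$ be the value of $s_{di}^i$ there. By Lemma~\ref{lemma:local}, all $i$ points of the circle with this value of $\alpha$ belong to $G$. Hence $\mathsf A_\alpha(i)=i/|G|$, and $i>J/8$. The left side of \eqref{eq:key} is therefore at least $p_dJ/(8|G|)$. For $J\ge8b$, this gives
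\begin{equation}\label{eq:pd2}
p_d\ll J^{-1/2}\log n.
\end{equation}

We use \eqref{eq:pd1} when $J\le\eta^{-2/3}$ and \eqref{eq:pd2} otherwise. In both cases $p_d\ll\eta^{1/3}\log n$. Since $wN$ has $n^{o(1)}$ divisors,
\[\sum_{d\mid wN}p_d\le n^{-\gamma/12+o(1)}.\]
For large $n$ this contradicts \eqref{eq:middle}. Therefore $G=G'$.\qed

\subsection{Monodromy}\label{ss:mono}
It remains to describe Kummer equivalence. Embed $\Kbar$ in $\C$. On the universal cover of $\CC^0(\C)$, a logarithm of $P$ has the form $\beta_1\tau+\beta_2$, where $\tau$ is the period and $\beta=(\beta_1,\beta_2)\in\R^2$ is the Betti map. Deck transformations change $\beta$ by the elements $\beta\mapsto L\beta+u$ of a subgroup
\[\Pi\subset\Z^2\rtimes\SL_2(\Z).\]

The linear part of $\Pi$ has finite index in $\SL_2(\Z)$ \cite[\S2.2]{UU21}. Its subgroup of translations has rank two, by a theorem of Corvaja and Zannier \cite{CZ}; see also \cite[Thm.~1.9]{Tropeano}. So $\Pi$ has finite index, and its closure in $\hat\Z^2\rtimes\SL_2(\hat\Z)$ contains the kernel of reduction modulo some integer $e\ge1$.

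Over the universal cover, $\CC_m(nP)$ splits into sheets indexed by $a\in\Z^2/m\Z^2$, with Betti coordinates $(n\beta-a)/m$. The element $(u,L)\in\Pi$ sends sheet $a$ to sheet $La+nu$, and the geometric components correspond to the orbits of this action.

A point $t\in\CC^0$ lies in $T_n$ if and only if, for a lift $\tilde t$, the vector $a=n\beta(\tilde t)$ is integral and $\gcd(a_1,a_2,n)=1$. We then call $a$ a \emph{label} of $t$. The point $O(t)$ lies on sheet $a$.

\begin{lemma}\label{lemma:labels}
Two points of $T_n\cap\CC^0$ with labels congruent modulo $e$ are Kummer equivalent as zeroes of $nP$.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the labels. It suffices to solve $La+nu=a'$ over each $\Z_\ell$, with $(u,L)$ trivial modulo $e$. If $\ell\nmid n$, take $L=1$ and $u=(a'-a)/n$. If $\ell\mid n$, then $a$ and $a'$ are primitive in $\Z_\ell^2$ and congruent modulo $e$. So there is a suitable $L$ with $La=a'$, and we take $u=0$.
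\end{proof}

\begin{lemma}\label{lemma:full}
Under the hypotheses of Theorem~\ref{thm:main}\textup{(4)}, we have $\Pi=\Z^2\rtimes\SL_2(\Z)$.
\end{lemma}

\begin{proof}
The map $j$ factors through the modular curve attached to the linear part of $\Pi$, so all cusps of that curve have width one. If $\mu$ is the index in $\PSL_2(\Z)$, the genus formula gives $0\le1+\mu/12-\mu/2$. Thus $\mu\le2$, and since the subgroup of index two has a cusp of width two, $\mu=1$. A subgroup of $\SL_2(\Z)$ which surjects onto $\PSL_2(\Z)$ contains $-1$, so the linear part is all of $\SL_2(\Z)$.

The translations in $\Pi$ then form a group $k\Z^2$. If a prime $\ell$ divides $k$, the affine action of $\Pi$ on $\F_\ell^2$ factors through $\SL_2(\Z)$. There is a multiplicative fiber, necessarily of type $I_1$. Near it $P$ is divisible by $\ell$, so the local monodromy, whose linear part is a transvection, fixes an affine line in $\F_\ell^2$.

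This transvection and a suitable conjugate generate $\SL_2(\Z)$, and their fixed lines are not parallel. So $\Pi$ has a fixed point in $\F_\ell^2$. This means that $P$ is divisible by $\ell$, a contradiction. Hence $k=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Apply Theorem~\ref{thm:group} and Proposition~\ref{prop:degree} to $\Lambda=\Z P$. The sets $T_n$ are pairwise disjoint, so $T_n$ avoids $\Sigma$ for large $n$. Then $D'_n$ is reduced, and part (1) follows.

The Betti map is a local diffeomorphism wherever $P$ is transverse to the Betti foliation, which is outside a finite set \cite[Cor.~7.2]{UU21}. So there is a small open set in the universal cover which injects into $\CC^0$ and which $\beta$ maps bijectively onto a square $\mathcal Q$. Let $a_0\in\Z^2$ be a vector whose coordinates are not both divisible by any prime factor of $\gcd(n,e)$. By M\"obius inversion, the number of $a\in n\mathcal Q\cap\Z^2$ with $a\equiv a_0\pmod e$ and $\gcd(a_1,a_2,n)=1$ is
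\begin{equation}\label{eq:count}
\frac{\operatorname{area}(\mathcal Q)}{e^2}\,n^2\prod_{\ell\mid n,\ \ell\nmid e}(1-\ell^{-2})+O(n\log n)\gg n^2.
\end{equation}
These vectors label distinct points of $T_n$. If $a_0$ is a label of $t$, all these points are conjugate to $t$, by Lemma~\ref{lemma:labels} and part (1). Since $\deg D'_n\ll n^2$, this proves part (2).

If $n$ is prime to $e$, multiplication by $n$ identifies $\CC_e(P)$ with $\CC_e(nP)$. Suppose that this curve is irreducible over $K$, and let $t,t'\in T_n$. After replacing $t'$ by a conjugate, $O(t)$ and $O(t')$ lie on the same geometric component. We may then choose labels congruent modulo $e$, so $t$ and $t'$ are conjugate. Conversely, by \eqref{eq:count} every class modulo $e$ contains a label, so the lifts of $T_n$ meet every component of $\CC_e(nP)$. This proves part (3).

Finally, in the situation of part (4), Lemma~\ref{lemma:full} allows us to take $e=1$.\qed

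\section{Examples and applications}\label{s:examples}
The non-unit hypothesis is easy to test. Suppose that a fiber of a Weierstrass model is the nodal cubic $y^2=(x-\xi)^2(x-\xi')$, and that $P$ meets it in a smooth point $(x_0,y_0)$. The corresponding element $u\in\G_m$ satisfies
\begin{equation}\label{eq:u}
u+u^{-1}=2+\frac{4(\xi-\xi')}{x_0-\xi}.
\end{equation}
So $P$ is a non-unit section whenever the last fraction is not an algebraic integer.

\subsection{An explicit sequence}
Over $\Q(z)$, consider
\[y^2=x^3+x^2+zx+9,\qquad P=(0,3).\]
The cubic has discriminant $-4z^3+z^2+162z-2223$. Its roots are distinct, being $3$-adically close to $1$, $3$, and $-3$. Thus there are three fibers of type $I_1$, and the fiber at infinity has type $III^*$. In particular, $j$ has only simple poles. By the height formula \cite{Shioda}, every non-zero section has height at least $1/2$, and $P$ has height $1/2$. So $P$ is not divisible.

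At the root near $3$, we have $\xi\equiv0$ and $\xi'\equiv-1$ modulo $3$, and \eqref{eq:u} shows that $P$ is a non-unit section. Hence $D'_n$ is irreducible over $\Q$ for all large $n$. The same holds over any given number field.

\subsection{The Legendre family}
Let $\alpha\ne0,1$ be algebraic, and let $P_\alpha$ be a point with abscissa $\alpha$ on $y^2=x(x-1)(x-\lambda)$. It is a section over a double cover of the $\lambda$-line. At $\lambda=0$ and $\lambda=1$, the fraction in \eqref{eq:u} is $-4/\alpha$ and $4/(\alpha-1)$ respectively. Unless both are algebraic integers, Theorem~\ref{thm:main} shows that every $\lambda$ at which $P_\alpha$ has order $n$ has degree $\gg n^2$ over $\Q$.

If $\alpha_1,\dots,\alpha_r$ are distinct odd primes, the value of $P_{\alpha_i}$ at $\lambda=0$ fails to be a unit exactly at the places over $\alpha_i$. These points therefore generate a group of rank $r$ to which Theorem~\ref{thm:group} applies.

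\subsection{Proof of Theorem~\ref{thm:density}}
The discriminant of \eqref{eq:family} is
\[\delta=16a_2^2(a_4^2-a_2a_3^2)-64a_4^3-27a_3^4+72a_2a_4a_3^2.\]
Outside a proper Zariski closed set of triples, $\delta$ is squarefree of degree $12d$ \cite[Thm.~1.7]{UU22}. All singular fibers are then of type $I_1$, so $j$ has only simple poles. A non-zero section $Q$ has height $2d+2(Q\cdot O)$, and $P\cdot O=0$. So $P$ is not divisible. It remains to show that $P$ is a non-unit section for a set of triples of density one.

Let $p\ge5$ be prime. Suppose that some $z_0\in\F_p$ satisfies
\begin{equation}\label{eq:event}
a_3(z_0)=a_4(z_0)=0,\qquad a_2(z_0)\ne0,\qquad a_4'(z_0)^2\ne a_2(z_0)a_3'(z_0)^2.
\end{equation}
Then $\delta$ has a zero of order exactly two at $z_0$ modulo $p$, so it has a $p$-adic root reducing to $z_0$. After completing the square, the fiber over that root has $\xi\equiv0$ and $\xi'\equiv-a_2(z_0)$. Since $x(P)=0$, formula \eqref{eq:u} shows that $P$ is a non-unit section.

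For a given $z_0$, a proportion $p^{-2}+O(p^{-3})$ of the triples modulo $p$ satisfy \eqref{eq:event}. For two given values of $z_0$, the proportion is at most $p^{-4}$. So a proportion at least $1/p-O(p^{-2})$ satisfy it for some $z_0$. These conditions are independent for different primes, and $\sum1/p$ diverges. The triples which satisfy none of them thus have density zero, and Theorem~\ref{thm:main}(4) completes the proof.\qed

\end{document}
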